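# Fourier's law in the stationary state of a chain with dilute anharmonic springs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We insert $M$ anharmonic springs, at mutual distance $R$, into a pinned harmonic chain. Langevin baths act on the two end particles, and all other particles obey Newton's equations. We prove that the linear response of the exact stationary state converges, as $R\to\infty$, to the solution of a linearized phonon Boltzmann equation. We then solve this equation for large $M$. The conductance is $(\kappa+o(1))/M$ with $0<\kappa<\infty$, and the temperature decreases linearly from the hot bath to the cold one. The strength $\lambda$ of the springs is small but independent of $M$ and $R$, and $\kappa$ is of order $\lambda^{-2}$.

## 1 Introduction

This paper derives Fourier's law for the stationary state of an anharmonic chain whose interior is purely Hamiltonian. For the harmonic chain between two Langevin baths, the stationary state is known explicitly [RLL, Na]. Its current does not decay with the length, and its temperature is flat in the bulk. Whether anharmonicity restores normal conduction is the problem posed in [BLR].

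Lefevere and Schenkel [LS] approached it by perturbation theory. At first order in a quartic on-site potential they found no trace of Fourier's law, and a temperature profile sloping the wrong way. They also raised the question of how the stationary states of finite chains are related to the kinetic theory of Peierls, which predicts a conductivity of order $\lambda^{-2}$ [ALS].

Since then, Fourier's law has been proved for chains with noise in the bulk [BLL, BO] and for a closure approximation [BK]. The heat equation has been derived for a harmonic chain under an external chaotic force [CLO], and subdiffusion has been proved for disordered chains with sparse anharmonicity [DHO]. Among mechanical gases, the classical result [LSp] concerns independent particles. Peng, Deng and Zou [PDZ] treat an interacting billiard by taking a rare-collision limit before the long-time limit, and leave open the stationary behaviour of the billiard itself. The estimates of [Me, Lu] do concern the true stationary state of a chain of $N$ oscillators, but require an anharmonicity of size $N^{-3}$ or less.

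The difficulty lies in the order of limits. A kinetic approximation controls a bounded number of collision times, whereas a stationary state is reached by letting time go to infinity first. We overcome this with a Malliavin calculus estimate, uniform in $R$, which shows that the boundary noise dominates a fictitious bulk thermostat of strength $s/R$. The response is then analytic in $s$ and continuous at $s=0$, uniformly in $R$. For large $s$ the dynamics is contracting and the limit can be computed. Analytic continuation removes the thermostat.

We obtain a current inversely proportional to the length, a linear profile with the correct orientation, and a formula for the conductivity which contains all orders in $\lambda$. We know of no earlier proof of these properties for the stationary state of an anharmonic chain without bulk noise. The result has three limitations. It is a statement in linear response. The spacing $R$ tends to infinity before $M$, as in a Boltzmann–Grad limit. Finally, the springs have bounded force and join second neighbours, so that they decouple from the phonons of zero velocity. The homogeneous quartic chain of [LS] remains open.

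Section 2 states the theorem and collects facts on the harmonic chain. Section 3 contains the Malliavin estimate. Section 4 studies one spring and formulates the kinetic equation, which is derived in Section 5 and solved in Section 6.

## 2 The chain and its stationary state

Let $M\ge1$, $R\ge4$, $N=(M+1)R-1$ and $\nu,\gamma>0$. With $q_0=q_{N+1}=0$, set

$$H=\sum_{x=1}^N\frac{p_x^2+\nu q_x^2}{2}+\sum_{x=0}^N\frac{(q_{x+1}-q_x)^2}{2}+\lambda\sum_{m=1}^MV(q_{mR+1}-q_{mR-1}).$$

The dynamics is

$$dq_x=p_x\,dt,\qquad dp_x=-\partial_{q_x}H\,dt+\mathbf 1_{x\in\{1,N\}}\big(-\gamma p_x\,dt+\sqrt{2\gamma T_x}\,dw_x\big).$$

**Assumption 2.1.** *$V$ is smooth and even, and $V^{(j)}$ is bounded for each $j\ge1$. For some $j_0$ and $c>0$, one has $\sum_{j=3}^{j_0}|V^{(j)}(r)|\ge c(1+|r|)^{-j_0}$.*

Examples are $1-\cos r$, $\sqrt{1+r^2}$ and $\log(1+r^4)$.

Let $e_x$ be the coordinate vectors and $d_x=e_{x+1}-e_{x-1}$, where $e_0=e_{N+1}=0$ in the finite chain. Put

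$$\phi_0=\sqrt2\,e_1,\qquad \phi_m=d_{mR}\quad(1\le m\le M),\qquad \phi_{M+1}=-\sqrt2\,e_N,$$

and let $r_m=\phi_m\cdot q$ and $f_m=\frac12(\phi_m\cdot p)^2$. The stationary mean of $f_m$ is the kinetic temperature at the $m$-th spring, or at an end particle. Let $\Theta_m$ be its derivative with respect to $T_1$ at $T_1=T_N=T$. The heat current $J$ is the stationary mean of $\gamma(p_N^2-T_N)$, so the conductance is $J'=\partial J/\partial T_1=\gamma\Theta_{M+1}$.

**Theorem 2.2.** *There is $\lambda_0=\lambda_0(V,\nu,T)>0$ such that the following holds for $0<|\lambda|\le\lambda_0$ and every $\gamma>0$.*

*(a) For every $M$, the quantities $J',\Theta_1,\dots,\Theta_M$ converge as $R\to\infty$. Their limits are given by (4.6) and (4.7) with $s=0$.*

*(b) There is $\kappa\in(0,\infty)$, independent of $\gamma$ and given by (6.5), such that*
$$\lim_{M\to\infty}\lim_{R\to\infty}MJ'=\kappa .$$
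*Moreover, $\lambda^2\kappa$ has a finite positive limit as $\lambda\to0$.*

*(c) The profile is linear:*
$$\lim_{M\to\infty}\lim_{R\to\infty}\ \max_{1\le m\le M}\Big|\Theta_m-\Big(1-\frac m{M+1}\Big)\Big|=0 .$$

Thus the conductivity $NJ'$ is asymptotic to $\kappa R$. By rescaling we take $T=1$. We decrease $\lambda_0$ finitely many times below, beginning with $|\lambda|\|V''\|_\infty\le1/4$. In Sections 2, 3 and 5, $R$ is large and constants may depend on $M$.

### 2.1 An auxiliary thermostat

Let $A$ be the adjacency matrix of $\{1,\dots,N\}$, and let

$$\Gamma=4-A^2=\sum_{x=1}^Nd_xd_x^{T}+2e_1e_1^{T}+2e_Ne_N^{T}>0. \tag{2.1}$$

For $s\ge0$ we add a Langevin thermostat at temperature $1$ with friction matrix $s\Gamma/R$. The physical chain is $s=0$. At $T_1=T_N=1$ the generator is

$$L_s=L_0-s\nabla_\Gamma^*\nabla_\Gamma,\qquad \nabla_\Gamma=R^{-1/2}\Gamma^{1/2}\nabla_p,$$

where the adjoint refers to the Gibbs measure $\mu$. We write $\Theta_m(s)$ for the corresponding responses. Let $\mathcal P$ be the space of smooth functions which, with all their derivatives, have polynomial growth.

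**Lemma 2.3.** *For all $s\ge0$ and $T_1,T_N>0$ there is a unique stationary state. For $f\in\mathcal P$, the equation $-L_su=f-\mu(f)$ has a unique centered solution $u=G_sf\in\mathcal P$. The derivative in $T_1$ of the stationary mean of $f$, at equilibrium, is $\gamma\mu(p_1\partial_{p_1}u)$.*

*Proof.* Here $N$ is fixed. The linear part of the drift is stable [Na] and the rest is bounded. The powers of a suitable positive quadratic form are therefore Lyapunov functions, locally uniformly in the temperatures. This gives stationary states with bounded moments.

Consider the combinations of Hörmander brackets with coefficients in $\mathcal P$. We claim that they contain all coordinate fields. This is clear for $s>0$. For $s=0$, suppose they contain $\partial_{p_y},\partial_{q_y}$ for $y\le x$. Bracketing $\partial_{q_x}$ with the drift gives $\partial_{p_{x+1}}$, unless $x=mR-1$, when it gives $\partial_{p_{x+1}}+\lambda V''(r_m)\partial_{p_{x+2}}$. In that case further brackets with $\partial_{q_x}$ give $V^{(j)}(r_m)\partial_{p_{x+2}}$ for $j\ge3$. Assumption 2.1 yields $\partial_{p_{x+2}}$, hence $\partial_{p_{x+1}}$. One more bracket with the drift gives $\partial_{q_{x+1}}$.

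For coefficients with bounded derivatives, the moments of the inverse Malliavin matrix are bounded polynomially in the starting point and in the inverse of the Hörmander constant at that point [KS]. Hence the semigroup $P_t$, $t>0$, maps functions of polynomial growth continuously into $\mathcal P$. Together with the Lyapunov bound and Arzelà–Ascoli, this makes $P_t$ quasi-compact on polynomially weighted spaces of continuous functions.

At equilibrium, an eigenfunction of $L_s$ with imaginary eigenvalue has zero Dirichlet form. It is then annihilated by all brackets, so it is constant. Thus $P_tf\to\mu(f)$ exponentially, and $u=\int_0^\infty(P_tf-\mu(f))\,dt$ belongs to $\mathcal P$. In particular every open set can be reached from every point. By the support theorem this property does not depend on the temperatures, and with the strong Feller property it gives uniqueness.

Finally, the stationary state $\mu_\delta$ at $T_1=1+\delta$ satisfies $\mu_\delta(f)-\mu(f)=\delta\gamma\mu_\delta(\partial_{p_1}^2u)$. Apply this identity once more to $\partial_{p_1}^2u$ and integrate by parts. ∎

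### 2.2 Harmonic response functions

We use the transform $\int e^{i\omega t}f(t)\,dt$ and identify a convolution in time with its multiplier. The spectral density $S_Y$ of a stationary process is the transform of its covariance. Define $k(\omega)$ by

$$\omega^2=\nu+2-2\cos k,\qquad |e^{ik}|<1\quad\text{for }\operatorname{Im}\omega>0,$$

and by continuity on the real axis. The band is $B=(\sqrt\nu,\sqrt{\nu+4})$, and $k$ maps it onto $(0,\pi)$. On $\pm B$ the function $k$ is odd, and $k'=\omega/\sin k$. For $0\le\operatorname{Im}\omega\le1$ the defining relation gives

$$|e^{ik}|\le\min\big(e^{-c\operatorname{Im}\omega},\,C(1+|\omega|)^{-2}\big).\tag{2.2}$$

In the harmonic chain on $\mathbb Z$, the displacement at $y$ responds to a force along $d_x$ with multiplier $\operatorname{sgn}(y-x)e^{ik|y-x|}$. The displacement along $d_{x+n}$ therefore responds with

$$g_0=g:=2e^{ik},\qquad g_{\pm1}=e^{2ik},\qquad g_n=2i\sin k\,e^{ik|n|}\quad(|n|\ge2).$$

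All these multipliers, and their products with $\omega$, are causal and bounded uniformly in the sites. They have integrable kernels, since $e^{ik}$ and $\omega e^{ik}$ belong to the Sobolev space $H^{3/4}$. The factor $\sin k$ cancels the singularity of $k'$, so for $|n|\le N+1$,

$$|g_n(\omega+\omega')-g_n(\omega)|\le C\big(R|\omega'|+|\omega'|^{1/2}\big).\tag{2.3}$$

For real $\omega$ we put $h=\operatorname{Im}g$ and $S=2h/\omega$. Thus $h=2\sin k$ on $\pm B$, and $h=0$ elsewhere.

For the finite chain without springs and end baths, define the matrix

$$\mathbf G^s_{mn}=\phi_m\cdot(\nu+2-A-\omega^2-i\omega s\Gamma/R)^{-1}\phi_n,\qquad 0\le m,n\le M+1 .$$

Let $\mathbf A$ be the symmetric tridiagonal matrix of size $M+2$ with zero diagonal and off-diagonal entries $\sqrt2,1,\dots,1,\sqrt2$. It is the adjacency matrix of the cycle of length $2(M+1)$, restricted to even functions. The method of images gives

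$$\mathbf G^0=g+2i\sin k\,\big(\mathbf C(e^{ikR})-1\big),\qquad \mathbf C(z)=\frac{1-z^2}{1+z^2-z\mathbf A},\tag{2.4}$$

and $\|\mathbf C(z)-1\|\le2|z|/(1-|z|)$.

For $s>0$ the stationary process satisfies

$$r=Z+\mathbf G^sF.\tag{2.5}$$

Here $F_m=-\lambda V'(r_m)$ at the springs. At the ends, $F_0=-\frac\gamma2\dot r_0+\sqrt{\gamma T_1}\,\dot w_1$, and similarly for $F_{M+1}$. The process $Z$ is the response to the auxiliary noise. It is Gaussian, with $S_Z=\frac2\omega\operatorname{Im}\mathbf G^s$.

**Lemma 2.4.** *Let $s>0$, $\mathbf D=\mathbf G^s-g$ and $\varrho=e^{-s\omega h}$. Then*

$$\limsup_{R\to\infty}\ \sup_{\omega\in\mathbb R}\,(1+\omega^2)\|\mathbf D\|\le C/s .$$

*For $\omega\in\pm B$, one has $\mathbf D-ih(\mathbf C(\varrho e^{ikR})-1)\to0$. Outside any neighbourhood of $\pm\bar B$, both $(1+\omega^2)\mathbf D$ and $(1+\omega^4)S_Z$ tend to zero uniformly.*

*Proof.* The last statement follows from (2.4) and the resolvent identity. Near $\pm\bar B$, put $\epsilon=\omega s/R$. Let $\tilde k=k_1+ik_2$, with $k_2\ge0$, be the solution near $k$ of $\cos\tilde k=\cos k-2i\epsilon\sin^2\tilde k$. With $j=2\cos\tilde k$, the matrix to be inverted is $(j-A)(1-i\epsilon(j+A))$. Its inverse is

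$$(1-2i\epsilon j)^{-1}\big[(j-A)^{-1}-i\epsilon(1-i\epsilon(j+A))^{-1}\big].$$

So $\mathbf G^s$ is given by (2.4) at $\tilde k$, up to a factor $1+O(\epsilon)$ and a term $O(\epsilon)$. The imaginary part of the equation for $\tilde k$ reads

$$\sin k_1\sinh k_2=2\epsilon(\sin^2k_1\cosh^2k_2-\cos^2k_1\sinh^2k_2).$$

Hence either $\sinh k_2\ge|\sin k_1|/2$ or $\sinh k_2\ge|\epsilon\sin k_1|$. In both cases $k_2\ge c|\epsilon\sin\tilde k|$, and the second term of (2.4) is at most $4|\sin\tilde k|/(Rk_2)\le C/s$. For fixed $\omega\in\pm B$ we have $\tilde k=k+2i\epsilon\sin k+O(\epsilon^2)$, which gives the stated limit. ∎

## 3 Malliavin calculus and a uniform bound on the response

Let $\mathbf x_t$, $t\in\mathbb R$, be the equilibrium process with $s=0$. Let $f$ be one of $f_1,\dots,f_{M+1}$ and $u=G_0f$. With norms in $L^2(\mu)$, set

$$\mathcal Y=\max_{1\le x\le N}\|d_x\cdot\nabla_pu\|,\qquad \mathcal D=\gamma\|\partial_{p_1}u\|^2+\gamma\|\partial_{p_N}u\|^2 .$$

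**Proposition 3.1.** *$\mathcal Y$ and $\mathcal D$ are bounded uniformly in $R$.*

We compensate a perturbation in the bulk by a variation of the boundary noise and integrate by parts, following the strategy of [HM]. The linearized equation with an external force $\varphi$ is

$$\ddot\xi+(\nu+2-A)\xi+\gamma(\dot\xi_1e_1+\dot\xi_Ne_N)+\sum_{m=1}^MW_m(\phi_m\cdot\xi)\phi_m=\varphi,\tag{3.1}$$

where $W_m(t)=\lambda V''(r_m(t))$.

Let $x_*$ attain the maximum in $\mathcal Y$. Consider a triple $\mathsf z=(y,b,\psi)$ of $L^2$ functions of time, with values in $\mathbb R^M\times\mathbb R\times\mathbb R$. Let $\xi$ be the retarded response of the harmonic chain on $\mathbb Z$ to the force $-\sum_mW_my_md_{mR}+bd_0+\psi d_{x_*}$. Define the bounded causal operator $\mathsf T$ by

$$(\mathsf T\mathsf z)_m=y_m-d_{mR}\cdot\xi=y_m+\sum_{n=1}^Mg_{(m-n)R}(W_ny_n)-g_{mR}\,b-g_{mR-x_*}\psi .$$

The restriction of $\xi$ to $\{1,\dots,N\}$ solves (3.1) with

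$$\varphi=\psi d_{x_*}+v-\sum_mW_m(\mathsf T\mathsf z)_m\phi_m,\qquad v=(\xi_0+\gamma\dot\xi_1+b)e_1+(\xi_{N+1}+\gamma\dot\xi_N)e_N.\tag{3.2}$$

The next two lemmas hold uniformly over all measurable $W$ with $|W_m|\le1/4$.

**Lemma 3.2.** *There is $\sigma_1>0$ such that $y\mapsto\mathsf T(y,0,0)$ has a causal inverse on $L^2[0,t]$ of norm at most $Ce^{\sigma_1t/R}$. If $\xi$ solves (3.1) with zero initial data and $\varphi$ acts only at the ends, then $|\phi_m\cdot\xi(t)|\le Ce^{\sigma_1t/R}\|\varphi\|_{L^2[0,t]}$.*

*Proof.* Conjugation by $e^{-\sigma_1t/R}$ moves the multipliers to the line $\operatorname{Im}\omega=\sigma_1/R$. On this line, by (2.2) and (2.4), the matrices $(g_{(m-n)R})$ and $\mathbf G^0$ differ from $g$ by $O(e^{-c\sigma_1}(1+|\omega|)^{-2})$.

The diagonal operators $1+gW_m$ have inverses of norm at most $2$. At the ends the diagonal multiplier is $1-i\omega\gamma g/2$, whose real part is at least $1$. For large $\sigma_1$, a Neumann series gives the first claim. It also bounds $\phi_m\cdot\xi$ and its time derivative in weighted $L^2$, which gives the second. ∎

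**Lemma 3.3.** *The map $(y,b)\mapsto\mathsf T(y,b,0)$ has a right inverse on $L^2[0,t]$ whose norm is bounded uniformly in $t$ and $R$.*

*Proof.* We first work on the whole line. The control $b$ will cancel the fast waves that the springs emit to the right. This is a lattice version of the sidewise argument for wave equations [Z].

Fix a large $k_*$. Choose an even $\rho\in C_c^\infty(\pm B)$ with $0\le\rho\le1$, equal to $1$ where $k'\le k_*$ and to $0$ where $k'\ge k_*+1$. Let $\eta_0\in C_c^\infty$ equal $1$ on $[-M(k_*+1),0]$. Define $\rho_n$ by multiplying the kernel of $\rho e^{-inRk}$ by $\eta_0(t/R)$. For $\sigma\in\{0,2\sigma_1\}$, put $E=e^{iRk-\sigma k'}$. For $1\le n\le M$ we have, uniformly in real $\omega$,

$$\rho_n(\omega+i\sigma/R)=\rho E^{-n}+o(1),\qquad g_{nR}(\omega+i\sigma/R)=ihE^n+o(1),$$

the main terms being zero off $\pm B$. For the first formula, write the left side as the integral of $(\rho e^{-inRk})(\omega-\omega'/R)$ against the transform of $e^{-\sigma t}\eta_0$, and expand $k$. The second follows by expansion inside the band, by smallness of $\sin k$ near its edges, and by exponential decay outside.

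With $b=\sum_n\rho_n(W_ny_n)$ we get $\mathsf T(y,b,0)=y+\tilde{\mathbf g}Wy$, where $\tilde{\mathbf g}_{mn}=g_{(m-n)R}-g_{mR}\rho_n$. Conjugate by the weight $e^{\sigma(k_*m-t/R)}$. Up to $o(1)$, the entries of $\tilde{\mathbf g}$ are then bounded as follows:

- on the diagonal, by $|g-i\rho h|\le2$;
- above it, by $2+2e^{2\sigma_1M}$;
- below it, by $|h|(1-\rho)\le C/k_*$.

So $1+\tilde{\mathbf g}W$ is a small perturbation of a triangular operator whose inverse is bounded independently of $k_*$. For large $k_*$ and $R$, the same Neumann series converge for both values of $\sigma$. We obtain a right inverse $\mathsf R$ which is bounded both in $L^2$ and in the norm $\|e^{-2\sigma_1t/R}\cdot\|$.

Now let $\mathsf f\in L^2(\mathbb R_+)$. Solve $\mathsf T(y,0,0)=\mathsf f$ on $[0,\Lambda_0R]$ by Lemma 3.2, and extend $y$ by zero. The remainder $\mathsf f_1=\mathsf f-\mathsf T(y,0,0)$ is supported in $t\ge\Lambda_0R$, and $\|\mathsf f_1\|\le Ce^{\sigma_1\Lambda_0}\|\mathsf f\|$. The weighted bound gives

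$$\|\mathbf 1_{t<0}\mathsf R\mathsf f_1\|\le Ce^{-\sigma_1\Lambda_0}\|\mathsf f\| .$$

For a large fixed $\Lambda_0$, the pair $(y,0)+\mathbf 1_{t>0}\mathsf R\mathsf f_1$ therefore solves the equation on $\mathbb R_+$ with error at most $\|\mathsf f\|/2$. Iteration removes the error. By causality we may restrict to $[0,t]$. ∎

*Proof of Proposition 3.1.* Let $2\le\Lambda\le R$ and $t_*=\Lambda R$. Constants $C$ do not depend on $\Lambda$. On $[0,t_*]$, let $\mathsf T_0$ be the map of Lemma 3.3. We use its right inverse of least norm, $\mathsf T_0^*(\mathsf T_0\mathsf T_0^*)^{-1}$, which depends smoothly on $W$.

*The perturbation.* Put $\psi(t)=\mathbf 1_{[-R,0]}(t)\,d_{x_*}\cdot\nabla_pu(\mathbf x_t)$, so that $\mathbf E\|\psi\|^2=R\mathcal Y^2$. Solve $\mathsf T\mathsf z^0=0$ for $\mathsf z^0=(y,b,\psi)$, first on $[-R,0]$ with $b=0$, then on $[0,t_*]$ with the right inverse. Extend $\mathsf z^0$ by zero. The two lemmas give $\|\mathsf z^0\|\le C\|\psi\|$.

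Let $\eta(t)$ be a fixed smooth function of $t/t_*$, equal to $1$ for $|t|\le t_*/2$ and to $0$ for $|t|\ge t_*$. Then $\mathsf T\eta\mathsf z^0=[\mathsf T,\eta]\mathsf z^0$, and this vanishes for $t<0$. By (2.3),

$$\|[\mathsf T,\eta]\|\le C\int|\hat\eta(\omega')|\big(R|\omega'|+|\omega'|^{1/2}\big)d\omega'\le C/\Lambda .$$

Let $\mathsf z^1$, supported in $[0,t_*]$, be the right inverse applied to $[\mathsf T,\eta]\mathsf z^0$. Then $\|\mathsf z^1\|\le C\|\psi\|/\Lambda$, and $\mathsf z=\eta\mathsf z^0-\mathsf z^1$ satisfies $\mathsf T\mathsf z=0$ for $t\le t_*$. Let $\Xi=(\xi,\dot\xi)$ be the associated solution of (3.1). The force (3.2) equals $v$ on $[0,t_*]$ and is adapted outside this interval.

*Integration by parts.* On an interval $[t_1,t_2]$, let $\pi(t)$ be the gradient of $u(\mathbf x_{t_2})+\int_t^{t_2}f$ with respect to $\mathbf x_t$, the noise being fixed. Duhamel's formula gives

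$$\nabla u(\mathbf x_{t_2})\cdot\Xi(t_2)+\int_{t_1}^{t_2}\nabla f\cdot\Xi=\pi(t_1)\cdot\Xi(t_1)+\int_{t_1}^{t_2}\pi_p\cdot\varphi .$$

The conditional expectation of $\pi(t)$ given the past is $\nabla u(\mathbf x_t)$. On $[0,t_*]$, the pair $\sqrt{2\gamma}(\pi_{p_1},\pi_{p_N})$ is the Malliavin derivative of

$$\Phi=u(\mathbf x_{t_*})-u(\mathbf x_0)+\int_0^{t_*}(f-1)\,dt,\qquad \mathbf E\Phi^2=2t_*\mathcal D .$$

Add the identities for $[-R,0]$, $[0,t_*]$ and $[t_*,t_2]$, and let $t_2\to\infty$. Since $\mathsf z$ has compact support, $\Xi(t_2)\to0$ in $L^2$. With $\delta(v)$ the Skorokhod integral over $[0,t_*]$, we obtain

$$R\mathcal Y^2=\mathbf E\!\int\!\nabla f\cdot\Xi-\mathbf E\!\int_{t\notin[0,t_*]}\!\!v\cdot\nabla_pu-\frac{\mathbf E[\Phi\,\delta(v)]}{\sqrt{2\gamma}}+\mathbf E\!\int\!\sum_m(\mathsf T\mathsf z)_mW_m\,\phi_m\cdot\nabla_pu.\tag{3.3}$$

*The first two terms.* Let $U$ be a stationary process, $\mathsf m$ a multiplier with integrable kernel, and $\mathsf f$ a random function supported in $[-R,t_*]$. Moving $\mathsf m$ onto $U$ and using the spectral theorem, we find

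$$\Big|\mathbf E\int(\mathsf m\mathsf f)\,U\,dt\Big|^2\le2t_*\|\mathsf m\|_\infty^2\,\mathbf E\|\mathsf f\|^2\,\mathbf EU(0)^2.\tag{3.4}$$

The first two terms of (3.3) are thus at most $C_\Lambda R\mathcal Y(1+\mathcal D^{1/2})$. For the second, we apply (3.4) on the whole line and Cauchy–Schwarz on $[0,t_*]$.

*The third term.* We condition on the past of time $0$ and use $\mathbf E\delta(v)^2\le\mathbf E\|v\|^2+\mathbf E\|Dv\|_{HS}^2$ [Nu, §1.3]. Lemma 3.2 gives $\|DW_m(t)\|\le C_\Lambda$ for $t\le t_*$.

The function $v$ is built in finitely many steps from fixed bounded operators, multiplications by $W$, and $(\mathsf T_0\mathsf T_0^*)^{-1}$. Its variation under a change $W'$ of $W$ is therefore a finite sum of bounded operators applied to products $W'_m\mathsf f$ with $\|\mathsf f\|\le C\|\psi\|$. Each product contributes at most $C\int|\mathsf f|^2\|DW_m\|^2dt$ to $\|Dv\|^2_{HS}$. Hence $\mathbf E\delta(v)^2\le C_\Lambda R\mathcal Y^2$, and the third term is at most $C_\Lambda R\mathcal Y\mathcal D^{1/2}$.

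*The last term.* We have $\mathsf T\mathsf z=[\mathsf T,\eta]\mathsf z^0-\mathsf T\mathsf z^1$. By (3.4), $\mathsf z^1$ contributes at most $C\Lambda^{-1/2}R\mathcal Y^2$. For stationary $U$, the spectral theorem and (2.3) give

$$\mathbf E\big\|[g_n^*,\eta]U\big\|_{L^2(dt)}^2\le C\,\mathbf EU(0)^2\int|\hat\eta(\omega')|^2(R^2\omega'^2+|\omega'|)\,d\omega'\le \frac{CR}\Lambda\,\mathbf EU(0)^2 .$$

So the commutator also contributes at most $C\Lambda^{-1/2}R\mathcal Y^2$.

Fixing $\Lambda$ large, we conclude that $\mathcal Y\le C(1+\mathcal D^{1/2})$. On the other hand, for $f=f_m$, Gaussian integration by parts gives

$$\mathcal D=\mu((f_m-1)u)=\tfrac12\mu\big((\phi_m\cdot p)\,\phi_m\cdot\nabla_pu\big)\le C(\mathcal Y+\mathcal D^{1/2}).$$

The two inequalities bound $\mathcal Y$ and $\mathcal D$. ∎

**Corollary 3.4.** *For $1\le m\le M+1$, the function $\Theta_m(s)$ extends analytically to $\operatorname{Re}s>0$ and is locally bounded there, uniformly in $R$. For $s>0$, one has $|\Theta_m(s)-\Theta_m(0)|\le C\sqrt s$.*

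*Proof.* By (2.1) and Proposition 3.1, $\|\nabla_\Gamma G_0f_m\|\le C$. For a vector $\mathbf v$ with entries in $\mathcal P$, the energy identity for $G_s\nabla_\Gamma^*\mathbf v$ gives

$$\|\nabla_\Gamma G_s\nabla_\Gamma^*\mathbf v\|\le s^{-1}\|\mathbf v\|,\qquad\|\partial_{p_1}G_s\nabla_\Gamma^*\mathbf v\|\le(\gamma s)^{-1/2}\|\mathbf v\| .$$

We use Lemma 2.3 and the identity $G_{s'}=G_s-(s'-s)G_{s'}\nabla_\Gamma^*\nabla_\Gamma G_s$. At $s=0$ it gives the last claim, as well as $\|\nabla_\Gamma G_{s'}f_m\|\le C$. Iterated at $s>0$, it expands $\Theta_m(s')$ in a power series whose $n$-th coefficient is at most $Cs^{1/2-n}$ for $n\ge1$. The discs $|s'-s|<s$ exhaust the half-plane. ∎

## 4 Scattering by one spring

In this section constants depend only on $V$ and $\nu$. A spring in the infinite chain, exposed to an incoming wave $Y$, has elongation $X$ and exerts a force $F$, where

$$X=Y+gF,\qquad F=-\lambda V'(X).\tag{4.1}$$

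The outgoing wave is $Y^+=X-\bar gF=Y+2ihF$.

Since $g$ has an integrable kernel, iteration gives, for small $\lambda$, a unique bounded solution $F=\mathcal F(Y)$. The map $\mathcal F$ is odd, commutes with time shifts, and is $C|\lambda|$-Lipschitz on stationary processes in $L^2$. Differentiating (4.1) shows that $D^n\mathcal F(Y)(0)$, for $n=1,2,3$, is a measure on $\mathbb R^n$ dominated by a fixed measure of mass $C|\lambda|$.

**Lemma 4.1.** *If $Y$ is centered Gaussian with spectral density $TS$, then $\mathbf E\dot X^2=2T$, and $(Y,Y^+)$ has the law of the time reverse of $(Y^+,Y)$.*

*Proof.* Take (2.5) with $M=1$ and all thermostats at temperature $T$. Then $r_1$ solves (4.1) with incoming wave $Z_1+(\mathbf DF)_1$. Let $R\to\infty$ and then $s\to\infty$. By Lemma 2.4, $(1+|\omega|)\mathbf DF\to0$ in $L^2$, and $S_{Z_1}\to TS$ in $L^1((1+\omega^2)d\omega)$. Hence $(r_1,\dot r_1)\to(X,\dot X)$ in law and in second moments.

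At equilibrium, $r_1$ is reversible in law and $\mathbf E\dot r_1^2=2T$, so the same holds for $X$. Time reversal exchanges $g$ and $\bar g$, and therefore $Y$ and $Y^+$. ∎

For a centered stationary Gaussian $Y$, write

$$\mathcal F(Y)=\chi Y+\zeta,$$

where $\chi$ is the multiplier of $\mathbf E D\mathcal F$ and $\zeta$ lies in the Wiener chaoses of order at least two. On $\pm B$ put

$$\alpha=1+2ih\chi,\qquad \mathsf e=S|\chi|^2-\tfrac2\omega\operatorname{Im}\chi+S_\zeta .\tag{4.2}$$

Then

$$S_{Y^+}=|\alpha|^2S_Y+4h^2S_\zeta=S+|\alpha|^2(S_Y-S)+4h^2\mathsf e.\tag{4.3}$$

From now on $\chi,\alpha,S_\zeta$ refer to $S_Y=S$, unless stated otherwise. In that case Lemma 4.1 gives $\mathsf e=0$, which is the fluctuation-dissipation relation

$$a:=1-|\alpha|^2=4h^2S_\zeta/S=2\omega hS_\zeta.\tag{4.4}$$

Let $(Y,Y')$ be jointly stationary and Gaussian, with $S_Y=S$. A prime will denote the derivative along $Y+\delta Y'$ at $\delta=0$. Functions on $B$ are extended evenly. When $S_Y'=S\theta$, we define

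$$K\theta=\mathsf e'/S_\zeta,\qquad \mathcal L\theta=a(\theta-K\theta),\qquad \mathcal T\theta=\tfrac12(\mathbf E\dot X^2)' .$$

By (4.3), $S_{Y^+}'=S(\theta-\mathcal L\theta)$. Thus $\mathcal L$ is the linearized collision operator.

**Lemma 4.2.** *For small $\lambda\ne0$ the following holds.*

*(a) $S_\zeta=\lambda^2S_*+O(|\lambda|^3)$ uniformly, where $S_*$ is continuous, positive on $\bar B$ and independent of $\lambda$.*

*(b) $\chi'$ and $S_\zeta'$ depend only on $S_Y'$, and $\|\chi'\|_\infty+\|S_\zeta'\|_\infty\le C|\lambda|\|S_Y'\|_1$. In particular $K$ is bounded from $L^1(B)$ to $L^\infty(B)$, and $|\mathcal T\theta|\le C\int_Bh|\theta|$.*

*(c) $\mathcal L$ is symmetric on $L^2(B)$ and $0\le\mathcal L\le C|\lambda|h$. Moreover $\mathcal L1=0$ and $\mathcal T1=1$.*

*Proof.* The covariance $C_Y$ is integrable. Suppose two functionals $\Psi_1,\Psi_2$ have derivatives dominated by measures of masses $m_1,m_2$. Gaussian interpolation then gives

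$$\int|\operatorname{Cov}(\Psi_1(t),\Psi_2(0))|\,dt\le\|C_Y\|_1m_1m_2.\tag{4.5}$$

(a) By (4.5), $F+\lambda V'(Y)$ has spectral density $O(\lambda^4)$. The Hermite expansion of $V'(Y)$ gives

$$S_*=\sum_{n\ge3,\ n\text{ odd}}\frac{\big(\mathbf EV^{(n+1)}(Y(0))\big)^2}{n!\,(2\pi)^{n-1}}\,S^{*n}.$$

Some coefficient is nonzero because $V'$ is not linear. Each $S^{*n}$ in the sum is positive on $\bar B$, because $S*S$ is positive near zero.

(b) Gaussian integration by parts gives

$$(\mathbf E\Psi)'=\tfrac12\iint C_Y'(t_1-t_2)\,\mathbf ED^2\Psi(dt_1,dt_2),\qquad\|C_Y'\|_\infty\le\|S_Y'\|_1 .$$

Taking $\Psi=D\mathcal F$ bounds $\chi'$. To compute $S_\zeta'$ we may keep $\chi$ fixed in $\zeta=F-\chi Y$, since $\zeta$ is uncorrelated with $Y$. Take $\Psi=\zeta(t)\zeta(0)$. Because $\mathbf E\zeta=\mathbf ED\zeta=0$, every term of $\mathbf ED^2\Psi$ is a covariance of two among $\zeta,D\zeta,D^2\zeta$. Integration in $t$ and (4.5) bound $S_\zeta'$. The bound on $\mathcal T$ follows from $S_X=|1+g\chi|^2S_Y+|g|^2S_\zeta$.

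(c) For $\theta\in C_c^\infty(B)$ let $N_\theta(Y)=\frac12Y\cdot(\theta/S)Y$. Consider the nonnegative form

$$[\Psi_1,\Psi_2]=\int\operatorname{Cov}(\Psi_1(t),\Psi_2(0))\,dt .$$

Integration by parts shows that $[N_\theta(Y),\Psi]=(\mathbf E\Psi)'$ when $S_Y'=S\theta$. Therefore

$$2\pi[N_\theta(Y),N_{\tilde\theta}(Y)]=\int_B\tilde\theta\theta,\qquad 2\pi[N_\theta(Y),N_{\tilde\theta}(Y^+)]=\int_B\tilde\theta(\theta-\mathcal L\theta).$$

By Lemma 4.1, both formulas remain true when $Y$ and $Y^+$ are exchanged. Hence

$$\int_B\tilde\theta\,\mathcal L\theta=\pi\big[N_\theta(Y)-N_\theta(Y^+),\,N_{\tilde\theta}(Y)-N_{\tilde\theta}(Y^+)\big],$$

which proves symmetry and positivity. By (4.4) and (b),

$$\int_B\theta\,\mathcal L\theta\le\int_Ba\theta^2+C|\lambda|\Big(\int_Bh|\theta|\Big)^2\le C|\lambda|\int_Bh\theta^2 .$$

The last two identities follow by differentiating Lemma 4.1 in $T$. ∎

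We fix $\lambda_0$ so small that $S_\zeta\ge c\lambda^2$ on $B$, $|\alpha-1|\le1/4$ and $\|\mathcal L\|\le1/2$.

A bath at temperature $1$ is a linear scatterer of the same kind. Substituting $r=Y+gF$ in its force gives $F=\chi Y+\zeta$, with

$$\chi=\frac{i\omega\gamma/2}{1-i\omega\gamma g/2},\qquad\zeta=\frac{\sqrt\gamma\,\dot w}{1-i\omega\gamma g/2},\qquad\alpha=\frac{1-i\omega\gamma\bar g/2}{1-i\omega\gamma g/2}.$$

Relation (4.4) is checked directly. We write $\chi_m,\alpha_m,a_m$ for the bath values when $m\in\{0,M+1\}$ and for the spring values otherwise. Bold letters denote the corresponding diagonal matrices.

For $\omega\in B$ define

$$\mathbf U(z)=\frac{\mathbf C(z)-1}{\mathbf C(z)+1}=z\,\frac{\mathbf A-2z}{2-z\mathbf A},\qquad\mathbf w(z)=(1-\mathbf U\boldsymbol\alpha)^{-1}\mathbf U .$$

The eigenvalues of $\mathbf U$ are finite Blaschke products vanishing at zero, and $\|\boldsymbol\alpha\|<1$. So $\mathbf w$ is symmetric, analytic on the closed unit disc, and vanishes at zero. With $\langle\cdot\rangle$ denoting the average over $\vartheta\in[0,2\pi]$, put

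$$\Pi^s_{mn}(\omega)=a_n\big\langle|\mathbf w_{mn}(\varrho e^{i\vartheta})|^2\big\rangle .$$

The kinetic equation is

$$\theta_m=\sum_{n=0}^{M+1}\Pi^s_{mn}\tau_n,\qquad\tau_0=1,\quad\tau_{M+1}=0,\quad\tau_m=K\theta_m\ \ (1\le m\le M).\tag{4.6}$$

Here $\theta_m(\omega)$ and $\tau_m(\omega)$ are the temperature responses of the waves received and emitted by the $m$-th scatterer. We will show that

$$\lim_{R\to\infty}\Theta_m(s)=\mathcal T\theta_m\quad(1\le m\le M),\qquad\lim_{R\to\infty}\gamma\Theta_{M+1}(s)=\frac1{2\pi}\int_Ba_{M+1}\theta_{M+1}\,d\omega.\tag{4.7}$$

Equation (4.6) resembles those for self-consistent reservoirs [BLL] and Büttiker probes [Bü]. In those models the reservoirs are postulated, while here they are produced by the anharmonic forces.

## 5 The limit of large spacing

In harmonic crystals, dispersion makes mixing random waves Gaussian [DKS]. We need a version of this fact which survives repeated nonlinear scattering. Its proof uses the contraction criterion of [NP].

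Fix a white noise with finitely many components. We identify a square integrable functional of it with the stationary process of its time shifts. We consider sequences of such functionals indexed by $R$, with the seminorm $\limsup_R\|\cdot\|_{L^2}$, modulo null sequences.

A *monomial* of degree $n\ge1$ is a multiple Wiener integral whose kernel, in frequency variables, is

$$\varphi(\omega_1,\dots,\omega_n)e^{iR\Psi},\qquad\Psi=\sum_{\emptyset\ne I\subset\{1,\dots,n\}}n_I\,k(\omega_I),\qquad\omega_I=\sum_{i\in I}\omega_i .$$

Here $n_I\in\mathbb Z$, and $\varphi\in L^2$ does not depend on $R$. We require $\varphi$ to vanish unless $\omega_I\in\pm B$ for all $I$ with $n_I\neq0$. The *delay* of the monomial is $n_{\{1,\dots,n\}}$. We use two spaces:

- $\mathcal G$ is the closed span of the monomials which have degree one or positive delay;
- $\mathcal Z$ is the closed span of the monomials of degree at least two and zero delay.

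Call a uniformly bounded sequence of multipliers *admissible* if it equals $\mathsf m(\omega,e^{ikR})+o(1)$ for almost every $\omega$, where $\mathsf m(\omega,\cdot)$ is analytic on the closed disc and is constant for $\omega\notin\pm B$. Multiplication by $\mathbf 1_{\pm B}e^{ikR}$ increases the delay by one. By dominated convergence, admissible multipliers therefore preserve $\mathcal G$. Those with $\mathsf m(\omega,0)=0$ also map $\mathcal Z$ into $\mathcal G$.

**Lemma 5.1.** *Inner products of monomials converge, and the limit is zero if the degrees or the delays differ. Real elements of $\mathcal G$ converge jointly to Gaussian processes. If $Y,Y'\in\mathcal G$ are real, then*

$$\mathcal F(Y)=\chi Y+\zeta,\qquad D\mathcal F(Y)Y'=\chi Y'+\chi'Y+\zeta',\qquad\zeta,\zeta'\in\mathcal Z .$$

*Here $\chi,\chi'$ and all limiting covariances are those computed from the Gaussian limits.*

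*Proof.* Suppose some $n_I$ is nonzero, and take $I$ maximal with this property. Differentiating $\Psi$ once in each variable of $I$ gives $n_Ik^{(|I|)}(\omega_I)$. Since $k$ is not a polynomial, $\Psi$ is analytic and nonconstant on each component of its domain. It therefore maps absolutely continuous measures to absolutely continuous measures. By Riemann–Lebesgue, $\int\varphi e^{iR\Psi}\to0$ for every $\varphi\in L^1$. This proves the first assertion.

Let $\mathsf k$ be a kernel of positive delay, and split its variables into two nonempty groups $x,y$. As an operator between the corresponding $L^2$ spaces, it satisfies

$$\|\mathsf k\|_{op}^4\le\int\mathsf k(x,y)\,\overline{\mathsf k(x,y')}\,\overline{\mathsf k(x',y)}\,\mathsf k(x',y') .$$

The phase of the integrand has a nonzero coefficient for the set of variables $(x,y)$. Hence $\|\mathsf k\|_{op}\to0$.

Now expand a product of generating monomials of $\mathcal G$ by the product formula for Wiener integrals. Suppose two factors are contracted along a nonempty proper subset of the variables of one of them. Then the term tends to zero, by the bound just proved and Cauchy–Schwarz. In the remaining terms, each factor is either untouched or completely paired with another one. This is Wick's formula. So all moments converge to Gaussian ones. Moreover, a Wick product of two or more factors is asymptotically the integral of their tensor product, which belongs to $\mathcal Z$.

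Substitution in polynomials thus extends to an isometry from $L^2$ of the limiting Gaussian family into our space of sequences. It sends the first chaos to $\mathcal G$ and the higher chaoses to $\mathcal Z$. It commutes with time shifts, hence with convolution by finite measures.

By convergence in law and polynomial approximation in Gaussian $L^2$, the isometry also commutes with Lipschitz functions, and with multiplication by a bounded Lipschitz function of another variable. The iterations that solve (4.1) and its linearization use only these operations, and converge uniformly in $R$. So the isometry commutes with $\mathcal F$ and $D\mathcal F$. The two formulas are the images of the Gaussian decomposition and of its derivative. ∎

**Proposition 5.2.** *For every sufficiently large $s$, there is a bounded solution of (4.6) for which (4.7) holds.*

*Proof.* Put $Y=r-gF$. Then (2.5) becomes

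$$Y=Z+\mathbf DF,\tag{5.1}$$

where $F_m=\mathcal F(Y_m)$ at the springs and $F_m=\chi_mY_m+\zeta_m$ at the ends. By Lemma 2.4, for large $s$ this is a contraction on stationary processes, uniformly in large $R$.

The law of its solution depends only on the law of the noises. We may therefore realize $Z$ as $S_Z^{1/2}$ applied to a white noise with $M+2$ components, independent of the baths. Asymptotically $S_Z^{1/2}$ is a continuous function of $e^{ikR}$, dominated in $L^2(d\omega)$, so $Z\in\mathcal G$. The decay of $\mathbf D$ in $\omega$ likewise places the bath terms $\mathbf D\zeta$ in $\mathcal G$.

*A linear identity.* Let $\boldsymbol\chi$ be diagonal, with $\|\mathbf D\boldsymbol\chi\|\le1/2$. Suppose that the $\zeta_m$ are asymptotically uncorrelated with each other, belong to $\mathcal Z$ at the springs, and are multiples of the bath noises at the ends. Put $\mathbf Q=(1-\mathbf D\boldsymbol\chi)^{-1}\mathbf D$ and

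$$\tilde Y=(1+\mathbf Q\boldsymbol\chi)Z+\mathbf Q\zeta\in\mathcal G.\tag{5.2}$$

By Lemma 2.4, $\mathbf Q=2ih\,\mathbf w(\varrho e^{ikR})+o(1)$ on $B$, with $\mathbf w$ formed from $\boldsymbol\alpha=1+2ih\boldsymbol\chi$, and $\mathbf Q\to0$ off the bands. We also have $S_Z=S+\frac2\omega\operatorname{Im}\mathbf D$ and

$$(1+\mathbf Q\boldsymbol\chi)(\operatorname{Im}\mathbf D)(1+\mathbf Q\boldsymbol\chi)^*=\operatorname{Im}\mathbf Q-\mathbf Q(\operatorname{Im}\boldsymbol\chi)\mathbf Q^* .$$

Distinct delays are orthogonal, so the limiting spectral density is obtained by averaging over the phase $kR$. The terms linear in $\mathbf Q$ have zero average. What remains is

$$S_{\tilde Y}=S+4h^2\big\langle\mathbf w\operatorname{diag}(\mathsf e_m)\mathbf w^*\big\rangle,\tag{5.3}$$

with $\mathsf e_m$ defined from $\chi_m$ and $S_{\zeta_m}$ by (4.2).

*Equilibrium.* Let $\boldsymbol\chi$ have its equilibrium value. Equation (5.1) says that $Y$ is a fixed point of (5.2), with $\zeta_m=\mathcal F(Y_m)-\chi Y_m$ at the springs. This map is again a uniform contraction. Subtracting the linear part in this way is a device from approximate message passing [MP].

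Start the iteration from independent Gaussian components with spectral density $S$. Suppose an iterate lies in $\mathcal G$ and has limiting spectral density $S$ times the identity. Its limiting components are then independent. By Lemma 5.1, the $\zeta_m$ satisfy the hypotheses of (5.3), and $\mathsf e_m=0$ by (4.4). So the next iterate has the same two properties, and hence so does $Y$.

*Linear response.* Let $T_1=1+\delta$, which multiplies $\zeta_0$ by $\sqrt{1+\delta}$. The contraction (5.1) is Gâteaux differentiable in $L^2$, so its fixed point has a derivative $Y'$ at $\delta=0$, which solves the linearized equation. By Lemma 5.1, iteration of that equation stays in $\mathcal G$. Thus $Y'\in\mathcal G$, and

$$Y'=\mathbf Q(\boldsymbol\chi'Y+\zeta'),$$

where $\chi_0'=\chi_{M+1}'=0$, $\zeta_0'=\zeta_0/2$ and $\zeta_{M+1}'=0$.

For distinct springs $m,n$, the limits of $\zeta_m$ and $\zeta_n'$ are uncorrelated. Indeed, $\zeta_n'$ is affine in $Y_n'$, with coefficients depending on $Y_n$, and $Y_n$ is independent of $Y_m$. Its conditional expectation given $Y_m$ is therefore affine in $Y_m$, and so is orthogonal to $\zeta_m$.

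Up to $O(\delta^2)$, the process $Y+\delta Y'$ is given by (5.2) with data $\boldsymbol\chi+\delta\boldsymbol\chi'$ and $\zeta+\delta\zeta'$. We may therefore differentiate (5.3). Since $\mathsf e_n=0$, we get

$$S_{Y_m}'=4h^2\sum_n\langle|\mathbf w_{mn}|^2\rangle\,\mathsf e_n'=S\sum_n\Pi^s_{mn}\,\mathsf e_n'/S_{\zeta_n}.$$

The ratios $\mathsf e'_n/S_{\zeta_n}$ equal $1$ and $0$ at the two ends, and are bounded at the springs by Lemma 4.2. Also $\Pi^s_{mn}\le\Pi^0_{mn}\le1$, by the algebraic identity (6.1) below. Hence $S'_{Y_m}=S\theta_m$, where $\theta$ is a bounded solution of (4.6).

Finally, $\Theta_m(s)=\mathbf E[\dot r_m\dot r_m']$. By the last statement of Lemma 2.4, the high frequencies of $\dot Y$ and $\dot Y'$ vanish in the limit. Lemma 5.1 then gives the first formula in (4.7). At the cold end, $r=(1+g\chi)Y+g\zeta$ and $r'=(1+g\chi)Y'$. The noise $\zeta_{M+1}$ enters the first chaos of $Y'$ only with positive delay, so the two are asymptotically uncorrelated. The second formula follows from

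$$\gamma\omega^2|1+g\chi_{M+1}|^2S=a_{M+1}.\qquad∎$$

## 6 Solving the kinetic equation

From here on constants may depend on $\lambda$ and $\gamma$, but not on $M$ or $\omega$. On $B$ we have $ch\le a_m\le Ch$.

### 6.1 Removing the auxiliary thermostat

On the unit circle $\mathbf U$ is unitary, which gives

$$\mathbf w\mathbf a\mathbf w^*=1+\mathbf w\boldsymbol\alpha+\bar{\boldsymbol\alpha}\mathbf w^*.\tag{6.1}$$

Averaging shows that the rows of $\Pi^0$ sum to one. The numbers $c_{mn}=a_m\Pi^0_{mn}$ are symmetric, and we regard them as conductances. Put

$$\mathcal E_\omega(\tau)=\sum_{m<n}c_{mn}(\tau_m-\tau_n)^2,\qquad\mathcal E=\int_B\mathcal E_\omega\,d\omega .$$

Since $\mathbf w=z\mathbf A/2+O(z^2)$, Parseval's identity gives

$$c_{m,m+1}\ge a_ma_{m+1}/4\ge ch^2.\tag{6.2}$$

Let $\Delta$ be the matrix $a(1-\Pi^0)$ restricted to $1\le m,n\le M$. It is the matrix of $\mathcal E_\omega$ with zero boundary values. On these indices, the nonnegative matrix (6.1) has entries $\delta_{mn}+2\operatorname{Re}(\alpha\mathbf w_{mn})$. Its entrywise square is nonnegative by Schur's theorem, and has average $\delta_{mn}+2|\alpha|^2\Pi^0_{mn}/a$. As $|\alpha|^2\ge1/2$, we obtain $0<\Delta\le a(1+a)$, and hence

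$$\Delta^{-1}\ge a^{-1}-1.\tag{6.3}$$

Consider a real solution of (4.6) in $L^2$ with $s=0$, allowing arbitrary constant boundary values. It is bounded, by Lemma 4.2(b). Let $\tau^0(\omega)$ minimize $\mathcal E_\omega$ with the same boundary values, and put

$$P_m=a_m(\theta_m-\tau_m)=\sum_nc_{mn}(\tau_n-\tau_m).$$

At the springs, $P=\mathcal L\theta=-\Delta(\tau-\tau^0)$. Write $(\cdot,\cdot)$ for the inner product of $L^2(B)^M$, and set

$$Q=(\theta,\mathcal L\theta),\qquad E=\mathcal E(\tau-\tau^0)=(P,\Delta^{-1}P).$$

Since $\theta=\tau+P/a$, we have

$$(P,\tau^0)=Q+E-(P,P/a).$$

From $0\le\mathcal L\le1/2$ we get $\|P\|^2\le Q/2$. By (6.3), the right side is therefore at least $Q/2$. From $0\le\mathcal L\le Ca$ we get $(P,P/a)\le CQ$, so the right side is also at least $E-CQ$. Consequently

$$E+Q\le C(P,\tau^0).\tag{6.4}$$

*Proof of Theorem 2.2(a).* For zero boundary values, (6.4) forces $\tau=0$ and hence $\theta=0$. The operator $K$ has a bounded kernel and is thus compact. So $1-\Pi^0K$ is invertible on $L^2(B)^M$.

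If $\mathbf w=\sum_{j\ge1}\mathbf w^{(j)}z^j$, then

$$\Pi^s_{mn}=a_n\sum_{j\ge1}|\mathbf w^{(j)}_{mn}|^2e^{-2js\omega h}.$$

Thus $\Pi^sK$ is a compact operator, analytic in $\operatorname{Re}s>0$ and norm continuous at $s=0$. By the analytic Fredholm theorem, the solution of (4.6) is meromorphic in $\operatorname{Re}s>0$ and continuous at $s=0$. The same is true of the right sides of (4.7).

By Proposition 5.2, Corollary 3.4 and Vitali's theorem, (4.7) holds for all small $s>0$. The uniform bound $|\Theta_m(s)-\Theta_m(0)|\le C\sqrt s$, at fixed $M$, extends it to $s=0$. ∎

### 6.2 The heat current

Put $\beta_m=(1-\alpha_m)/(1+\alpha_m)$ and $b_m=\operatorname{Re}\beta_m=a_m/|1+\alpha_m|^2$, and drop the index for the springs. At the ends, $\beta_m=\omega\gamma\sin k/(1-i\omega\gamma\cos k)$. In all cases $ch\le b_m\le|\beta_m|\le Ch$. Define

$$\kappa=\frac1{2\pi}\int_B\kappa(\omega)\,d\omega,\qquad\kappa(\omega)=2b^2\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{\sin^2\vartheta\,\sin^2\xi}{|\cos\xi-\cos\vartheta+i\beta\sin\vartheta|^4}\,\frac{d\vartheta\,d\xi}{(2\pi)^2}.\tag{6.5}$$

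Let $\ell_m=1-m/(M+1)$, and return to the boundary values $1$ and $0$.

**Lemma 6.1.** *One has $0<\kappa<\infty$. As $M\to\infty$, both $M\mathcal E(\ell)$ and $M\mathcal E(\tau^0)$ tend to $2\pi\kappa$.*

*Proof.* For $z=e^{i\vartheta}$, one has $\mathbf U^{-1}+1=-4i\sin\vartheta\,(\mathbf A-2z)^{-1}$. With $\mathbf d=(1+\boldsymbol\alpha)^{-1}$, it follows that

$$\mathbf w=-\mathbf d+4i\sin\vartheta\;\mathbf d\mathbf H^{-1}\mathbf d,\qquad\mathbf H=\mathbf A-2\cos\vartheta+2i\boldsymbol\beta\sin\vartheta .$$

For $m\ne n$ we thus have $c_{mn}=\langle c_{mn}(\vartheta)\rangle$, where

$$c_{mn}(\vartheta)=16b_mb_n\sin^2\vartheta\,|\mathbf H^{-1}_{mn}|^2 .$$

We first find an integrable majorant. Put $\eta=h|\sin\vartheta|$. The imaginary part of $\mathbf H$ has a definite sign, and $\|\mathbf H^{-1}\|\le C/\eta$. Let $\mathbf H_0=\mathbf A-2\cos\xi_0$, where $2\cos\xi_0=2\cos\vartheta-i\eta$ and $\rho=\operatorname{Im}\xi_0>0$. Since $\|\mathbf H-\mathbf H_0\|\le C\eta$, both $\mathbf H^{-1}\mathbf H_0$ and $\mathbf H_0\mathbf H^{-1}$ are uniformly bounded. With $\mathbf X=\operatorname{diag}(m)$, the identity $[\mathbf X,\mathbf H^{-1}]=-\mathbf H^{-1}[\mathbf X,\mathbf A]\mathbf H^{-1}$ now gives

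$$\|[\mathbf X,\mathbf H^{-1}]\|_{HS}\le C\|[\mathbf X,\mathbf H_0^{-1}]\|_{HS}.$$

By the method of images,

$$|(\mathbf H_0^{-1})_{mn}|\le\frac{Ce^{-\rho|m-n|}}{|\sin\xi_0|\,(1-e^{-\rho M})}.$$

Moreover $\eta\le C\rho|\sin\xi_0|$ and $|\sin\xi_0|^2\le\sin^2\vartheta+C\eta$. Hence

$$\frac1M\sum_{m,n}(m-n)^2c_{mn}(\vartheta)\le\frac{C\eta^2}{|\sin\xi_0|^2\rho^3}\le\frac{C|\sin\xi_0|}{\eta}\le C\big(h^{-1}+\eta^{-1/2}\big).\tag{6.6}$$

This is integrable in $(\vartheta,\omega)$, because $d\omega=h\,dk/(2\omega)$.

Fix $\omega$ and $\vartheta$ with $\eta>0$. Since $\mathbf H$ is tridiagonal and has a uniformly bounded inverse, the entries of $\mathbf H^{-1}$ decay exponentially, uniformly in $M$. Far from the ends they converge to the Fourier coefficients of $(2\cos\xi-2\cos\vartheta+2i\beta\sin\vartheta)^{-1}$. Also $c_{mn}(\vartheta)\le C$, so $c_{m,m+n}$ converges to a limit $c_n$ far from the ends. Parseval's identity gives $\sum_{n\ge1}n^2c_n=\kappa(\omega)>0$. By (6.6) and dominated convergence, $M\mathcal E_\omega(\ell)\to\kappa(\omega)$ and $M\mathcal E(\ell)\to2\pi\kappa<\infty$.

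It remains to bound $\mathcal E(\tau^0)$ from below, since $\mathcal E(\tau^0)\le\mathcal E(\ell)$. Fix $\omega$ and integers $n_0\le m_0$. By (6.2), $\tau^0$ tends to its boundary values within any fixed distance of the ends. For $n\le n_0$, therefore,

$$\sum_{m=m_0}^{M-m_0}(\tau^0_m-\tau^0_{m+n})=n+o(1).$$

By Cauchy–Schwarz, the sum of the squares of these differences is at least $(n^2-o(1))/M$. Letting $M$, $m_0$ and $n_0$ tend to infinity in this order gives $\liminf M\mathcal E_\omega(\tau^0)\ge\kappa(\omega)$. Fatou's lemma finishes the proof. ∎

*Proof of Theorem 2.2(b).* At the springs $\int_BP_m=0$, because $\mathcal L$ is symmetric and $\mathcal L1=0$. Hence

$$(P,\tau^0)=(P,\tau^0-\ell)\le E^{1/2}\mathcal E(\tau^0-\ell)^{1/2}.$$

By Lemma 6.1, $\mathcal E(\tau^0-\ell)=\mathcal E(\ell)-\mathcal E(\tau^0)=o(1/M)$. So (6.4) yields

$$Q+\mathcal E(\tau-\ell)=o(1/M).\tag{6.7}$$

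Using (4.7), and writing $\mathcal E(\cdot,\cdot)$ for the bilinear form, we find

$$2\pi\lim_{R\to\infty}J'=\int_BP_{M+1}=\sum_{m=0}^{M+1}(1-\ell_m)\int_BP_m=\mathcal E(\ell,\tau)=\mathcal E(\ell)+o(1/M).$$

By Lemma 6.1 this proves the asymptotics of the conductance.

For the dependence on $\lambda$, substitute $\cos\xi=\cos\vartheta+(\operatorname{Im}\beta+by)\sin\vartheta$ in (6.5). This gives

$$b\,\kappa(\omega)=\frac2\pi\Big\langle\int_{\mathbb R}\frac{\big(1-(\cos\vartheta+(\operatorname{Im}\beta+by)\sin\vartheta)^2\big)_+^{1/2}}{|\sin\vartheta|\,(1+y^2)^2}\,dy\Big\rangle .$$

Since $|\beta|\le1$, the integrand is at most $2|\sin\vartheta|^{-1/2}(1+|y|)^{1/2}(1+y^2)^{-2}$. So $b\,\kappa(\omega)\to1$ boundedly as $\lambda\to0$. By (4.4) and Lemma 4.2(a), $b=\lambda^2\omega\sin k\,S_*(1+O(\lambda))$. Therefore

$$\lim_{\lambda\to0}\lambda^2\kappa=\frac1{2\pi}\int_0^\pi\frac{dk}{\omega(k)^2\,S_*(\omega(k))}\in(0,\infty).\qquad∎$$

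### 6.3 The temperature profile

*Proof of Theorem 2.2(c).* We use (4.7), Lemma 4.2 and $\theta_m=\tau_m+P_m/a$ to write

$$\Big|\lim_{R\to\infty}\Theta_m-\ell_m\Big|=|\mathcal T(\theta_m-\ell_m)|\le C\int_Bh|\theta_m-\ell_m|\le C\|P\|+C\int_Bh|\tau_m-\ell_m| .$$

The first term is at most $CQ^{1/2}$. Since $\tau_0=\ell_0$, the bound (6.2) and Cauchy–Schwarz give

$$h^2|\tau_m-\ell_m|^2\le CM\mathcal E_\omega(\tau-\ell).$$

By (6.7), both terms tend to zero uniformly in $m$. ∎

**Remark.** The proof shows that $\int_Bh|\theta_m-\ell_m|\to0$. Thus, for large $M$, the waves reaching a spring have the same temperature at all frequencies. This is the local equilibrium on which the Peierls theory rests.
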